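# Succinct Suffix Arrays with Square-Root-Logarithmic Access Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Since the FM-index (2000), suffix array representations of size $nH_k+o(n\log\sigma)$ bits, or even $(1+o(1))n\log\sigma$ bits, have needed about $\log_\sigma n$ steps to return one entry. We reduce this to $\sqrt{\log_\sigma n}\,(\log\log n)^{O(1)}$ worst-case time, including for binary texts. More generally, we halve the exponent at each point of the Grossi–Vitter trade-off. The square-root bound also holds for reporting occurrences in a dynamic compressed document collection, and for two-dimensional range reporting in $(1+o(1))n\log n$ bits.

## 1. Introduction

Let $T$ be a text of length $n$ over $[\sigma]=\{0,\dots,\sigma-1\}$, with $\sigma\ge2$. Its suffix array SA lists the suffixes in sorted order, ISA is the inverse permutation, and $\mathrm{LCE}(p,p')$ is the length of the longest common prefix of two suffixes. Write

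$$L=\log_\sigma n,\qquad \lambda=\log\log n .$$

If $n_w$ counts the occurrences of $w$ in $T$, the $k$-th order empirical entropy is given by
$$nH_k=\sum_{z\in[\sigma]^k}\sum_a n_{za}\log(n_{z\bullet}/n_{za}),\qquad n_{z\bullet}=\sum_a n_{za}.$$
We use a word RAM with $\Theta(\log n)$-bit words and assume $n$ is large. Strings are passed packed, with $\Theta(\log\sigma)$ bits per letter.

### Previous results

**Succinct indexes.** The FM-index [FM05] and its successors [GGV03, FMMN07, BN14] use $nH_k$ bits plus lower-order terms, and sample every $s$-th text position. The samples cost $\Theta((n/s)\log n)$ bits, and an SA query walks up to $s$ steps to a sample. Redundancy $O(n\log\sigma/\tau)$ therefore costs $\Theta(\tau L)$ steps.

Munro, Nekrich and Vitter [MNV15] showed that dynamic collections can almost match static indexes. All their entropy-bounded indexes inherit this trade-off.

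**Larger indexes.** Grossi and Vitter [GV05] obtain time $O(L^\epsilon)$ with a hierarchy in which each level is a full encoding of the text; see also [Rao02, GGV03]. Using $c$ levels and a sparse sample gives leading coefficient $c$ and about $L^{1/c}$ steps.

**Recent work.**

- Thankachan [Tha26a] answers ISA queries in doubly logarithmic time in $n\log\sigma+o(n\log\sigma)+O(n)$ bits. His SA bound is larger by a factor $\tau L$.
- Kempa and Kociumaka answer ISA queries in constant time in $O(n\log\sigma)$ bits [KK26a]. They also prove an $\Omega(\lambda/\log\lambda)$ lower bound for SA queries on binary texts in $O(n)$ bits [KK26b].
- Function inversion gives indexes with $O(n/s)$ words in addition to the text [BBM26], and SA queries in $\tilde O(s^3)$ time [Tha26b].

To my knowledge, no structure of $(1+o(1))n$ bits was known to answer SA queries on binary texts in $\log^{1-\Omega(1)}n$ time.

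**Range reporting.** For $n$ points in rank space, $O(n\log n)$ bits allow $O(\log^\epsilon n)$ time per reported point [Cha88, CLP11]. With $(1+o(1))n\log n$ bits, the best bound I know is $O(\log n/\lambda)$ per point [BHMM09].

### New results

**Theorem 1.** Fix an integer $c\ge1$ and $0<\alpha<1$. Let $0\le k\le\alpha L-1$, and let $1\le\tau\le(\log n)^{1/3}$ be an integer. Every $T\in[\sigma]^n$ can be represented in
$$c\cdot nH_k+O(n\log\sigma/\tau)\ \text{ bits}$$
so that SA, ISA and LCE queries take worst-case time
$$t=L^{1/(2c)}\,(\tau\lambda)^{O(1)},$$
and any $m$ consecutive letters can be extracted in time $O(t+m/L^{1-1/(2c)})$. If $\log\sigma\ge\tau\lambda$, then $t=O(\tau L^{1/(2c)})$.

The main case is $c=1$ and $\tau=\lceil\lambda\rceil$, which gives **$nH_k+o(n\log\sigma)$ bits and time $\sqrt L\,\lambda^{O(1)}$**. Taking $\tau\approx\log^\delta n$ gives redundancy $O(n\log\sigma/\log^\delta n)$ and time $\log^{1/2+O(\delta)}n$.

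**Theorem 2.** In the same space, the occurrences of a pattern of length $m$ can be counted in time $O(m/L^{1-1/(2c)}+\lambda t)$, and then reported in time $O(t)$ each.

For a document collection, define $E_k$ by the formula for $nH_k$, counting only occurrences inside documents.

**Theorem 3.** Fix $\epsilon>0$ and $0<\alpha<1$, and let $0\le k\le\alpha\log_{\sigma+1}n-1$. A changing collection of $\rho$ nonempty documents of total length at most $n$ can be maintained in $E_k+o(n\log\sigma)+O(\rho\log n)$ bits, with these costs:

- reporting all $\mathrm{occ}$ occurrences of a length-$m$ pattern takes $(1+m/L+\mathrm{occ})\sqrt L\,\lambda^{O(1)}$ time;
- inserting a document takes $O(\log^\epsilon n)$ time per letter;
- deleting a document takes $O(\log^\epsilon n)+\sqrt L\,\lambda^{O(1)}$ time per letter.

Update times are expected and amortized. An insertion may temporarily use $O(\log\sigma)$ further bits per inserted letter.

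In this space, [MNV15] needs $\omega(L)$ time per occurrence, although its updates are not amortized.

**Theorem 4.** For $\tau$ as in Theorem 1, a set of $n$ points in $[n]^2$, one per row and column, can be stored in $(1+O(1/\tau))n\log n$ bits. The points in a query rectangle are then reported in time $(1+\mathrm{occ})\sqrt{\log n}\,(\tau\lambda)^{O(1)}$.

The exponents of $\tau\lambda$ are not optimized. I do not prove that the square root is optimal, and the $\log^\epsilon n$ bound for unrestricted $O(n\log\sigma)$ space is not improved.

### The idea

Store the text once, as a Burrows–Wheeler transform over blocks of $\ell$ letters. From a suffix that starts at a block boundary, a sample is then $\tau L/\ell$ steps away. The difficulty is to reach a block boundary from an arbitrary suffix. The classical solution stores a second encoding of the text for this purpose.

That encoding can be avoided. For each $j\le\ell$, stably sorting the stored blocks by their last $j$ letters gives the order of the suffixes that start $j$ letters before a boundary. One stored array thus lets us evaluate $\ell$ different permutations. We invert all of them using cycle shortcuts.

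A shortcut needs only $O(\ell\log\sigma)$ bits, so we can afford one for every $\tau\ell$ suffixes. The total time is $O(\tau\ell+\tau L/\ell)$, which is smallest at $\ell=\sqrt L$.

This construction also spends $O(\lambda)$ bits per suffix, which is too much for small alphabets. We therefore apply it only to a sparse set of suffixes. The others are recovered by function inversion inside small groups.

## 2. Standard tools

Keys below have $O(\log n)$ bits. In (T1)–(T4), $n/\log^{O(1)}n\le M\le O(n)$.

- **(T1)** A sequence of length $M$ over an alphabet of size $a\le\log^{O(1)}n$ supports access, rank and select in constant time, in $O(M\log 2a)$ bits [FMMN07].
- **(T2)** A monotone minimal perfect hash function maps each of $M$ given keys to its rank in constant time, in $O(M\lambda)$ bits [BBPV09].
- **(T3)** The position of a range minimum or maximum in an array of length $M$ can be found in constant time from $O(M)$ bits, without the array [FH11].
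- **(T4)** A nondecreasing sequence of $M$ integers in $[0,U]$, where $U\ge M$, supports constant-time access in $O(M\log(2U/M))$ bits (Elias–Fano coding).
- **(T5)** For $R$ keys, $O(R\log n)$ bits support predecessor search in $O(\lambda)$ time [Wil83] and static dictionary lookup in constant time [FKS84]. The predecessor structure can be updated in $O(\lambda)$ expected amortized time.
- **(T6)** Suppose a sequence has $R$ runs of equal symbols. With $O(R\log n)$ bits we can convert, in $O(\lambda)$ time and in either direction, between an index and the pair (its symbol, the number of earlier occurrences of that symbol).

For (T6), store both descriptions of each run start and apply (T5) to each.

## 3. Two indexes for sorting permutations

For an array $W$, let $\pi_W(i)$ be the position of entry $i$ after $W$ is stably sorted. The first lemma combines known techniques: cycle shortcuts [Hel80, MRRR12], chunking [GMR06], and monotone hashing [GOR10, BN14].

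**Lemma 5.** Let $W\in[q]^M$, where $q\le M$ and $M$ is as in Section 2, and let $d\ge1$ be an integer. There is an index of $O(M(\lambda+(\log q)/d))$ bits, not including $W$, such that:

- $\pi_W$ takes one access to $W$ and constant time;
- $\pi_W^{-1}$ takes $O(d)$ accesses and time.

*Proof.* Applying (T2) to the keys $(W[i],i)$ computes $\pi_W$.

Cut $W$ into chunks of $q$ entries. Applying (T2) to the keys $(\lfloor i/q\rfloor,W[i],i)$ computes the permutation $\theta$ that stably sorts each chunk in place.

Consider the number of occurrences of symbol $a$ in chunk $u$. There are at most $2M$ such counts, and they sum to $M$. Write them in unary twice, once in $(a,u)$ order and once in $(u,a)$ order, and store both bit strings by (T1). Given $\pi_W(i)$, the first string yields $a=W[i]$, the chunk $u$ of $i$, and the number of earlier $a$'s in that chunk. The second string then yields $\theta(i)$.

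It remains to invert $\theta$. On every cycle longer than $d$, mark every $d$-th element. This makes $O(M/d)$ marks, which we record in a bit vector. At each mark store the previous mark on its cycle. Cycles stay inside chunks, so this takes $\lceil\log q\rceil$ bits per mark.

To invert $y$, follow $\theta$ until returning to $y$ or reaching a mark. In the second case, jump to the previous mark and continue until $y$ is reached. The element visited just before $y$ is the answer. This takes $O(d)$ steps. ∎

The next lemma is slower, but can use much less than one bit per element. It is an instance of selection by function inversion [FN99, ACDI24]. We give a direct proof using rainbow chains [Oec03].

**Lemma 6.** Let $G\le n$ be an odd prime, let $\gamma=\lceil\log G\rceil$, and suppose $G\ge\tau^3\gamma^5$. Every total order on $[G']$, where $G'\le G$, has an index of $O(G/\tau)$ bits with the following property. Given a comparison oracle, the rank of an element and the element of a given rank can be found with $(\tau\gamma)^{O(1)}$ comparisons and time.

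*Proof.* Add dummy largest elements so that $G'=G$. Put
$$g=\tau\gamma,\qquad d=\tau\gamma^2,\qquad K=\lfloor G/(4gd)\rfloor\ge1.$$
Store the elements of ranks $0,g,2g,\dots$, using $O(G/\tau)$ bits. Binary search then evaluates $f(x)=\lfloor\mathrm{rank}(x)/g\rfloor$ with $O(\gamma)$ comparisons. Each fiber $f^{-1}(y)$ has at most $g$ elements. Both queries reduce to listing one fiber and sorting it.

*Tables.* A table uses $d$ maps $\varphi_i(u)=\xi_iu+\eta_i \bmod G$, with independent uniform coefficients. Each $u\in[K]$ starts a chain
$$u_0=u,\qquad x_i=\varphi_i(u_{i-1}),\qquad u_i=f(x_i)\quad(1\le i\le d).$$
A chain is *kept* if no other chain has the same endpoint $u_d$. The table stores the maps and the sorted pairs $(u_d,u)$ of the kept chains. It *covers* $x$ if $x=x_i$ for some $i$ on a kept chain.

*Coverage.* Fix $x$, $u$ and $i$. Chain $u$ has $x_i=x$ with probability $1/G$. Condition on this event. It determines $\eta_i$ and leaves all other coefficients independent and uniform.

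Suppose another chain $u'$ is distinct from chain $u$ before step $j$. Given the earlier maps, $x'_j-x_j=\xi_j(u'_{j-1}-u_{j-1})$ is uniform and independent of $x_j$. The chains therefore merge at step $j$ with probability at most $g/G$. Hence chain $u$ fails to be kept with probability at most $Kdg/G\le1/4$.

Also, the probability that some chain visits $x$ at a step $j\ne i$ is at most $Kd/G\le1/4$.

Let $F_{u,i}$ be the event that chain $u$ is kept and has $x_i=x$, and that no chain visits $x$ at another step. We have shown that $\Pr[F_{u,i}]\ge1/(2G)$. These events are disjoint, since two chains that visit $x$ at the same step merge. So one table covers $x$ with probability at least $Kd/(2G)\ge1/(16g)$.

By a union bound, $16g(\gamma+1)$ independent tables cover every element with probability at least $1/2$. Fix tables that do. Their size in bits is
$$O\big(g\gamma\,(K+d)\,\gamma\big)=O(G/\tau+\tau^2\gamma^5)=O(G/\tau).$$

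*Listing $f^{-1}(y)$.* For each table and each $i$, set $u_i=y$ and compute the resulting endpoint. If that endpoint is stored, rerun its chain from the start, and output $x_i$ if $f(x_i)=y$. Every element of the fiber is covered, so it is found. This uses $O(g\gamma d^2)$ evaluations of $f$ in the worst case. ∎

## 4. Proof of Theorem 1

### 4.1 Parameters and notation

Add a letter $\bot$ smaller than all others. Letters now take $\beta=\lceil\log(\sigma+1)\rceil$ bits, and $2^\beta\le2\sigma\le\sigma^2$. Set
$$b=\lceil\tau\lambda/\beta\rceil,\qquad v=b^2,\qquad \kappa=(1-\alpha)/4,\qquad B=\max\{1,\lfloor(\kappa L/v)^{1/(2c)}\rfloor\}.$$
Then
$$\lambda/b\le\beta/\tau. \tag{1}$$
If $\log\sigma\ge\tau\lambda$, then $b=1$. If $b>1$, then $b\beta\le2\tau\lambda$ and $v\beta=o(\log n)$.

Let $\ell_i=vB^{2i-1}$ for $1\le i\le c$, and let $s_i=vB^{2i}$ for $1\le i<c$. Let $s_c$ be the least multiple of $\ell_c$ that is at least $\tau L$. Each term of $v,\ell_1,s_1,\dots,\ell_c,s_c$ divides the next. Since $\frac12(\kappa L/v)^{1/(2c)}\le B\le L^{1/(2c)}$, we have
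$$\ell_c=\Omega(L^{1-1/(2c)}),\qquad s_i/\ell_i=O(\tau L^{1/(2c)}). \tag{2}$$
Also $\ell_c\le\max(v,\kappa L)$. Checking the three cases $\ell_c\le\kappa L$, $\ell_c=v=1$ and $\ell_c=v>1$ gives
$$\sigma^k2^{\beta\ell_c}\le n^{(1+\alpha)/2}. \tag{3}$$

Let $N$ be the least multiple of $s_c$ greater than $n$. Pad $T$ with $\bot$ to length $N$, and read positions modulo $N$. Let $R_p$ be the infinite periodic string starting at $p$.

The $N$ strings $R_p$ are distinct. Those starting with $\bot$ come first. The others have the same order and pairwise common prefix lengths as the suffixes of the original text.

For $A\subseteq\mathbb Z_N$ and $p\in A$, let $\mathrm{rank}_A(p)=|\{p'\in A:R_{p'}<R_p\}|$, and let $\mathrm{pos}_A$ be its inverse. To *support $A$* means to compute both functions. Supporting $\mathbb Z_N$ gives SA and ISA, after shifting ranks by $N-n$. Write $\langle\ell\rangle$ for the set of multiples of $\ell$ in $\mathbb Z_N$.

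### 4.2 One compressed copy of the text

Fix $\ell\in\{\ell_1,\dots,\ell_c\}$. Define an array of length $N/\ell$ by
$$W[\mathrm{rank}_{\langle\ell\rangle}(p)]=T[p-\ell..p)\qquad(p\in\langle\ell\rangle).$$
We compress it by block coding, in the spirit of [FV07].

**Lemma 7.** $W$ can be stored in $nH_k+O(N\lambda/\ell)$ bits with constant-time access.

*Proof.* For $z\in[\sigma]^k$, put $n_{\bullet z}=\sum_a n_{az}$ and $Q(a\mid z)=n_{az}/n_{\bullet z}$. If $n_{\bullet z}=0$, take $Q(\cdot\mid z)$ to be uniform. With $F(x)=x\log x$,
$$\sum_{i=0}^{n-k-1}-\log Q\big(T[i]\mid T[i+1..i+k]\big)=\sum_zF(n_{\bullet z})-\sum_{|w|=k+1}F(n_w).$$
Replacing $n_{\bullet z}$ by $n_{z\bullet}$ turns the right side into $nH_k$. These counts differ for at most two strings $z$, and then only by one. So the sum is $nH_k+O(\log n)$.

For $Y\in[\sigma]^\ell$, let $Q(Y\mid z)$ be the product of the probabilities of the letters of $Y$, each conditioned on the next $k$ letters of $Yz$. This is a probability distribution on $[\sigma]^\ell$. For each $z$, tabulate all $Y$ in order of decreasing probability. The $j$-th string has probability at most $1/j$, so writing $j$ in binary takes at most $1-\log Q(Y\mid z)$ bits.

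If $T[p-\ell..p+k)$ contains no $\bot$, encode $T[p-\ell..p)$ in this way with $z=T[p..p+k)$. The blocks are disjoint, so the codes total at most $nH_k+O(\log n)+N/\ell$ bits. The remaining $\log^{O(1)}n$ blocks are flagged and stored verbatim. Code boundaries take $O(N\lambda/\ell)$ bits by (T4).

The context $z$ is a prefix of $R_p$, so equal contexts are consecutive in $W$. A bit vector marking the changes identifies the table to use. By (3), all tables together take $n^{1-\Omega(1)}$ bits. ∎

### 4.3 The main step

**Lemma 8.** Let $\ell\mid s\mid N$, and let $A$ be a union of $a\ge1$ residue classes modulo $\ell$. Suppose $\langle s\rangle$ is supported in time $t'$. With
$$nH_k+O(N\beta/\tau+|A|\lambda)$$
additional bits, $A$ is supported in time $t'+O(a\tau+s/\ell)$. Moreover, $m$ consecutive letters can be extracted in time $t'+O((s+m)/\ell)$.

*Proof.* Write $A=\bigcup_{j\in J}(\langle\ell\rangle-j)$, where $J\subseteq\{1,\dots,\ell\}$ and $|J|=a$. Store $W$ by Lemma 7.

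Let $W_j[r]$ be the last $j$ letters of $W[r]$. Each array $W_j$ is accessible in constant time and needs no storage of its own. Since $R_{p-j}=T[p-j..p)\,R_p$, we have
$$\mathrm{rank}_{\langle\ell\rangle-j}(p-j)=\pi_{W_j}\big(\mathrm{rank}_{\langle\ell\rangle}(p)\big)\qquad(p\in\langle\ell\rangle). \tag{4}$$
In particular, $\pi_{W_\ell}$ steps $\ell$ positions backward within $\langle\ell\rangle$.

For each $j\in J\cup\{\ell\}$, store the index of Lemma 5 for $W_j$, with $q=2^{\beta j}$ and $d=a\tau$. The condition $q\le N/\ell$ follows from (3). These indexes take
$$O\!\left(a\cdot\frac N\ell\Big(\lambda+\frac{\beta\ell}{a\tau}\Big)\right)=O(|A|\lambda+N\beta/\tau)$$
bits in total.

Store two more sequences by (T1), in $O(|A|\lambda)$ bits. The first lists the class $j$ of each element of $A$, in sorted order. It converts between ranks in $A$ and ranks within a class. The second marks the elements of $\langle s\rangle$ in the sorted order of $\langle\ell\rangle$.

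*Computing $\mathrm{pos}_A(r)$.* Find the class $j$ and the rank within it. Let the unknown answer be $p-j$. By (4), inverting $\pi_{W_j}$ gives $\mathrm{rank}_{\langle\ell\rangle}(p)$, in time $O(a\tau)$. Apply $\pi_{W_\ell}$ until a marked rank is reached, after $e<s/\ell$ steps. One call to $\mathrm{pos}_{\langle s\rangle}$ gives $p-e\ell$, and hence $p-j$.

*Computing $\mathrm{rank}_A(p-j)$.* Take the first multiple of $s$ at or after $p$. Obtain its rank in $\langle s\rangle$, and from that its rank in $\langle\ell\rangle$. Step backward to $p$, apply $\pi_{W_j}$, and convert the class rank to a rank in $A$.

*Extraction.* Start at the first multiple of $s$ after the substring and step backward, reading $W$. ∎

Store both functions for $\langle s_c\rangle$ explicitly, in $O((N/s_c)\log n)=O(n\log\sigma/\tau)$ bits. For $i=c,c-1,\dots,2$, apply Lemma 8 with $\ell=\ell_i$, $s=s_i$ and $A=\langle s_{i-1}\rangle$. In these applications $a=B$.

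Finally apply it with $\ell=\ell_1$, $s=s_1$ and $A=D$, where
$$D=\{p:\ p\bmod v<b\ \text{ or }\ b\mid p\}.$$
Here $a=(2b-1)B$.

Every set $A$ used has size at most $2N/b$. By (1), the total space is $c\,nH_k+O(n\log\sigma/\tau)$ bits. By (2), $D$ is supported in time
$$t_0=O(\tau b\,L^{1/(2c)}).$$
The application with $\ell=\ell_c$ extracts $m$ letters in time $O(t_0+m/\ell_c)$, as required. If $b=1$, then $D=\mathbb Z_N$, and SA and ISA are finished.

### 4.4 Comparisons and LCE

The set $D$ is a difference cover, as in [BK03]. Given $p\ne p'$, choose $\delta_1\in[v]$ with $v\mid p+\delta_1$. Then choose $\delta_2\in[b]$ with $b\mid p'+\delta_1+\delta_2$. For $\delta=\delta_1+\delta_2<2v$, both $p+\delta$ and $p'+\delta$ lie in $D$.

To compare $R_p$ and $R_{p'}$, extract their first $\delta$ letters, which occupy $O(1)$ words. If these agree, compare the ranks of $p+\delta$ and $p'+\delta$ in $D$. This takes $O(t_0)$ time.

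The same shift reduces LCE to two positions in $D$, where we adapt Sadakane's encoding [Sad07]. For $x\in D$, let $h(x)$ be the common prefix length of $R_x$ and its predecessor in $D$, or $0$ if it has none. Since $D+v=D$, we have $h(x+v)\ge h(x)-v$.

Thus $x+h(x)$, for $0\le x<N$, is nondecreasing along each residue class modulo $v$, and is at most $2N$. By (T4), all values of $h$ take $O(|D|\lambda)$ bits. Also store (T3) for the array $r\mapsto h(\mathrm{pos}_D(r))$.

The LCE of the elements of ranks $r<r'$ is the minimum of this array over $(r,r']$. One range-minimum query and one call to $\mathrm{pos}_D$ find it. So LCE takes $O(t_0)$ time.

### 4.5 The remaining suffixes

Assume $b>1$. Let $X=b\,2^{\beta b}\lceil\log^3n\rceil$, and choose a prime $G\in[X,2X]$. Then $\log G=O(\tau\lambda)$ and $G=n^{o(1)}$. Lemma 6 applies, because
$$\tau^3\lceil\log G\rceil^5=O(\tau^8\lambda^5)=o(\log^3 n).$$

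Partition the positions into $\lceil N/G\rceil$ groups of size at most $G$, according to
$$\Gamma(p)=\lfloor\mathrm{rank}_{\mathbb Z_N}(p+b)/G\rfloor .$$
For a position $p$, let $j\in[b]$ satisfy $b\mid p+j$, and define
$$\mathrm{code}(p)=jN/b+\mathrm{rank}_{\langle b\rangle}(p+j).$$
This is a bijection from $\mathbb Z_N$ to $[N]$. Add a bit vector marking $\langle b\rangle$ in the sorted order of $D$. Then code and its inverse both take $O(t_0)$ time.

**Claim.** The sequence of values $\Gamma(p)$ has $O(N/\log^3n)$ runs, whether the positions are listed by rank or by code.

*Proof.* In rank order, the positions with a given string $T[p..p+b)$ are consecutive and sorted by $R_{p+b}$. In code order, the same holds for the positions with a given $j$ and a given string $T[p+j..p+b)$.

Either list therefore splits into at most $b2^{\beta b}$ intervals on which $\Gamma$ is nondecreasing. Each interval contributes at most $\lceil N/G\rceil$ runs. ∎

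Call the rank of $p$ within its group its *local rank*. Call its index within the group in code order its *name*. Store both sequences of the claim by (T6), in $O(N/\log^2n)$ bits. They provide the conversions
$$\mathrm{rank}_{\mathbb Z_N}(p)\leftrightarrow(\Gamma(p),\text{local rank}),\qquad \mathrm{code}(p)\leftrightarrow(\Gamma(p),\text{name}).$$

Two names in a known group can be compared in $O(t_0+\lambda)$ time: convert them to codes, then to positions, and use Section 4.4. So Lemma 6, applied to each group, converts between names and local ranks. These indexes take $\lceil N/G\rceil\cdot O(G/\tau)=O(N/\tau)$ bits.

Composing the conversions
$$\text{rank}\leftrightarrow(\Gamma,\text{local rank})\leftrightarrow(\Gamma,\text{name})\leftrightarrow\text{code}\leftrightarrow\text{position}$$
supports $\mathbb Z_N$ in time $(t_0+\lambda)(\tau\log G)^{O(1)}=L^{1/(2c)}(\tau\lambda)^{O(1)}$. This proves Theorem 1. ∎

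## 5. Pattern matching: proof of Theorem 2

Call a block of $\mu=\lceil L\rceil$ letters a *metasymbol*. Pad the pattern to a whole number of metasymbols, once with $\bot$ and once with the largest letter. The two ends of its suffix array interval are found by ranking these padded strings among the equally long prefixes of the $R_p$. Equal prefixes count as smaller only for the second string. Let $P$ be either padded string.

**Ranking among samples.** Sample every $\lceil\log^2n\rceil$-th string $R_p$ in sorted order. Store the compacted trie of the samples over metasymbols. A node stores its depth, its leaf range, and the first metasymbols of its outgoing edges, using (T5). Leaves store text positions. This takes $O(n/\log n)$ bits.

Use blind search [FG99]. Descend by the branching metasymbols of $P$ for as long as possible, take any leaf below, and compare it with $P$ by extraction. This identifies the point on the traversed path where $P$ ends or leaves the trie.

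If $P$ leaves at a node, one predecessor search ranks it among the samples. Otherwise, the leaf range below that point and the comparison already made give the rank. The cost is $O(m/\ell_c+t+\lambda)$.

**Ranking within a gap.** Binary search between two consecutive samples makes $O(\lambda)$ comparisons. Maintain a string $R_x$ and its common prefix length $e$ with $P$, starting with the leaf above.

To compare $P$ with $R_y$, compute $\mathrm{LCE}(x,y)$. If it is less than $e$, then $R_y$ compares with $P$ as it does with $R_x$. Otherwise compare $R_y$ with $P$ from offset $e$ onward, replace $x$ by $y$, and update $e$. Extract $R_y$ in pieces of $\Theta(t\ell_c)$ letters, each costing $O(t)$ time.

Since $e$ never decreases, the total time is $O(\lambda t+m/\ell_c)$. Each occurrence then costs one SA query. ∎

## 6. Dynamic collections: proof of Theorem 3

In this section $c=1$ and $\tau=\lceil\lambda\rceil$.

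### 6.1 Construction in small space

**Lemma 9.** For any fixed $\epsilon>0$, the index of Theorems 1 and 2 can be built in $O(n\log^\epsilon n)$ expected time and $O(n\log\sigma)$ bits, at the cost of a factor $O(\lambda)$ in query times.

*Proof.* Within these bounds, first build a temporary compressed suffix array that answers SA and ISA queries in $O(\log^{\epsilon/2}n)$ time [HSS09, KK26a]. Scanning it produces the marking vectors and the class sequence, which we store as a binary wavelet tree. This gives access to $W$, the codes and $\Gamma$, and, by (4), to each $\pi_{W_j}$ and its inverse.

- Each function (T2) is built in $\lceil\log n\rceil$ batches of consecutive keys. A batch needs $O(n)$ bits of workspace, and a query finds its batch by binary search. Sorted keys come from $\pi_{W_j}^{-1}$, or from sorting one chunk at a time.
- The unary counts are written by scanning these sorted keys. Shortcuts are built one chunk at a time. Chunks and coding tables have size $n^{1-\Omega(1)}$.
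- Each group index takes $O(G\log G)$ expected time once its ranks are known. We draw tables until they cover every element.
- The inequality $h(x+v)\ge h(x)-v$ lets us compute $h$ with $O(N)$ letter comparisons per residue class. The structure (T3) is built with $O(N)$ array accesses and $O(N)$ bits [FH11].
- The sampled trie is built from $O(n/\log^2n)$ LCE queries and extractions.

In total we make $n\lambda^{O(1)}$ elementary operations and calls to the temporary index. ∎

### 6.2 The dynamic structure

We follow the framework of [MNV15]: a small uncompressed buffer, static pieces, and lazy deletion. Append a new separator letter $\#$ to each document.

**Buffer.** The buffer holds fewer than $n_0=n/\log^2n$ letters. Parse each buffered document into metasymbols from each of its first $\mu$ offsets, padding with $\#$. Keep the resulting strings in a dynamic generalized suffix tree [AFGGP94], with children stored in predecessor structures.

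This uses $O(n_0\log n)=o(n)$ bits and $O(\lambda)$ expected amortized update time per letter. A query takes $O((1+m/L)\lambda+\mathrm{occ})$ time, since the last, partial metasymbol of the pattern selects a range of children.

**Insertions.** A *piece* is a static index on a concatenation of documents. A document of length at least $n/\tau$ gets a private piece, which is never rebuilt and is discarded when the document is deleted.

Other documents enter the buffer. If the buffer would reach $n_0$ letters, its contents and the new document become an *ordinary* piece instead. Whenever two pieces shorter than $n/\tau$ have the same value of $\lfloor\log(\text{length})\rfloor$, merge them.

There are then $O(\lambda)$ pieces, and each ordinary piece has length at most $2n/\tau$. After an insertion, a letter takes part in $O(\lambda)$ merges. Every piece has length at least $n_0$, so Theorem 1 applies to it with alphabet size $\sigma+1$ and a slightly larger $\alpha$.

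**Deletions.** Each piece keeps the intervals and identifiers of its live documents in a predecessor structure. A dictionary maps identifiers to locations. These take $O(\rho\log n)$ bits in total.

Cut each suffix array into blocks of $\tau$ ranks, and store the number of live suffixes in each block. Keep a bit vector of the blocks with a nonzero count, and a predecessor structure on its nonzero words. This takes $O(n\log\tau/\tau)=o(n)$ bits. Deleting a document from an ordinary piece costs one ISA query and one counter update per letter.

When $n/\tau$ dead letters have accumulated, discard the old ordinary pieces one at a time and reinsert their live documents, merging only new pieces. By Lemma 9, all rebuilding costs $\lambda^{O(1)}\log^\epsilon n$ amortized time per updated letter. Decreasing $\epsilon$ gives the stated bounds.

Rebuilding an ordinary piece needs $O(n\log\sigma/\tau)$ bits of workspace. Allocating pieces in pages of $\sqrt n$ words makes fragmentation negligible.

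**Queries.** Search the buffer. In each piece, find the pattern's interval by Theorem 2 and visit the blocks with a nonzero count that meet it. Decode their entries and report the live ones inside the interval. Apart from two boundary blocks per piece, every visited block yields an occurrence. This gives the stated query time.

**Entropy.** For a piece $S$, the quantity $|S|H_k(S)$ is at most its code length under any order-$k$ model. We use one model for all pieces.

After a context that contains $\#$ or has no continuation in a live document, predict uniformly. Otherwise mix the empirical distribution of the live documents, with weight $1-1/\tau$, and the uniform distribution on all $\sigma+1$ letters, with weight $1/\tau$. Then:

- live letters whose context lies inside their document cost at most $E_k+O(n/\tau)$ bits in total;
- the first $k$ letters and the separator of a live document cost $O(\log n)$ bits;
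- each of the $O(n/\tau)$ dead letters costs at most $\log(\tau(\sigma+1))$ bits.

The sum is $E_k+o(n\log\sigma)+O(\rho\log n)$. The redundancies of the pieces add $O(n\log\sigma/\tau)$. ∎

## 7. Range reporting: proof of Theorem 4

Let $b=\lceil\tau\lambda\rceil$. Let $\ell$ be the least multiple of $b$ that is at least $\sqrt{\log n}$, and let $w$ be the least multiple of $\ell$ that is at least $\log n$. Then $w=\log n+O(\sqrt{\log n})$.

Write each $y$-coordinate as $w$ bits $y_1\cdots y_w$, most significant first. Let $O_j$ list the points in order of the key $(y_j\cdots y_1,\,x)$. Thus $O_0$ is the order by $x$, and $O_{j+e}$ is obtained from $O_j$ by stably sorting on $y_{j+e}\cdots y_{j+1}$. We first show how to retrieve the point of a given rank in any $O_j$.

**Levels divisible by $b$.** For each multiple $j<w$ of $\ell$, store the strings $y_{j+\ell}\cdots y_{j+1}$ in the order $O_j$. This takes $nw$ bits in total.

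For $e=b,2b,\dots,\ell$, apply Lemma 5 to the last $e$ bits of these strings. Use $d=\tau$ when $e=\ell$, and $d=\ell$ otherwise. All these indexes take
$$O\big((w/b)\,n\lambda+(w/\ell)\,n\ell/\tau\big)=O(nw/\tau)$$
bits.

From a rank at a level divisible by $b$, at most one inversion reaches a level divisible by $\ell$. At most $w/\ell$ further inversions reach $O_0$ and give $x$. A forward pass then reads $y$. The time is $O(\ell+\tau w/\ell)=O(\tau\sqrt{\log n})$.

**Other levels.** Consider $O_{j+e}$, where $b\mid j$ and $0<e<b$. Choose a prime $G$ between $2^b\lceil\log^3n\rceil$ and twice that number. Cut $O_j$ into groups of $G$ consecutive points.

By stability, the sequence of group numbers along $O_{j+e}$ has at most $2^e\lceil n/G\rceil$ runs. So (T6) converts a rank into a group and a local rank. Lemma 6 then finds the point, making its comparisons by retrieving points from $O_j$. This takes $O(n/\tau)$ bits per level and time $\sqrt{\log n}\,(\tau\lambda)^{O(1)}$.

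**Reporting.** We use a sparse version of the reduction in [CLP11]. At each level, store every $\lceil\log^2n\rceil$-th key by (T5). Also store (T3) for the minimum and for the maximum $y$-coordinates of blocks of $\tau$ consecutive points. This adds $O(n/\tau)$ bits per level.

Consider a query $[x^-,x^+]\times[y^-,y^+]$ with $y^-<y^+$. Let $j$ be the first bit at which $y^-$ and $y^+$ differ. The answer consists of two sets of points with $x\in[x^-,x^+]$:

- those that share their first $j$ bits with $y^-$ and have $y\ge y^-$;
- those that share their first $j$ bits with $y^+$ and have $y\le y^+$.

In each case, the prefix and the $x$-range define an interval of $O_j$. It is found by predecessor search and $O(\lambda)$ point retrievals.

For the first set, scan the two boundary blocks. Among the interior blocks, scan the one with the largest maximum. Stop if it contains no answer, and otherwise recurse on both sides of it. This scans $O(1+\mathrm{occ})$ blocks. The second set is symmetric. If $y^-=y^+$, the answer is a single interval of $O_w$.

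The total space is $nw+O(nw/\tau)=(1+O(1/\tau))n\log n$ bits. ∎
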